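\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{main}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\D}{\mathcal D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\hh}{\mathfrak h}
\newcommand{\one}{\mathbf 1}
\newcommand{\ee}{\mathbf e}

\begin{document}
\title{Vinogradov Systems in Boxes with Unequal Sides}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the solutions of translation invariant monomial systems when the unknowns range over a box with arbitrary sides. For the two-dimensional Parsell--Vinogradov system of degree $k\ge2$ in $2s$ unknown points, we prove a single asymptotic formula, with a power saving, for rectangles of every shape. It consists of the Hardy--Littlewood term and a term coming from single rows, and it holds if and only if $s>\binom{k+2}{3}$. In every dimension, we determine the number of solutions up to an arbitrarily small power of the longest side, for all such systems, all boxes and all $s$. We also obtain an asymptotic formula whenever the whole box, or one family of coordinate slices, dominates by a power.
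\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $\D\subset\Z_{\ge0}^d\setminus\{0\}$ be a finite set containing the unit vectors $e_1,\dots,e_d$. We always assume that $\D$ is a \emph{down-set}: if $a\in\D$ and $0\ne b\le a$ with $b\in\Z_{\ge0}^d$, then $b\in\D$. We identify the torus $\T^{\D}$ with the polynomials $P(x)=\sum_{a\in\D}\alpha_ax^a$ having coefficients in $\mathbb R/\Z$. For positive integers $N=(N_1,\dots,N_d)$, set $B(N)=\prod_i\{1,\dots,N_i\}$ and
$$F_N(P)=\sum_{x\in B(N)}e(P(x)),\qquad M_p(N)=\int_{\T^{\D}}|F_N(P)|^p\,dP .$$
Then $M_{2s}(N)$ is the number of solutions $x_j,y_j\in B(N)$ of the system
\begin{equation}\label{system}
x_1^a+\dots+x_s^a=y_1^a+\dots+y_s^a\qquad(a\in\D).
\end{equation}
Put $\kappa_i=\sum_{a\in\D}a_i$. For large $p$, the circle method suggests that
\begin{equation}\label{HL}
M_p(N)\sim C_p(\D)\prod_{i=1}^dN_i^{p-\kappa_i},\qquad
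C_p(\D)=\sum_{P_0\in(\mathbb Q/\Z)^{\D}}|S(P_0)|^p\int_{\mathbb R^{\D}}|\mathcal I(\xi)|^p\,d\xi .
\end{equation}
Here $S(P_0)$ is the mean of $e(P_0(x))$ over a period, and $\mathcal I(\xi)=\int_{[0,1]^d}e(\sum\xi_ax^a)\,dx$.

For $d=1$, the estimation of $M_{2s}(N)$ is Vinogradov's mean value problem. In 2016, Wooley \cite{W1} found the sharp exponent in degree three, and Bourgain, Demeter and Guth \cite{BDG} found it in all higher degrees. See also \cite{W2}.

\subsection{Multidimensional Theory}
In 1976, Arkhipov and Chubarikov \cite{AC} proved a mean value theorem for $d\ge2$. For cubes $N_1=\dots=N_d$ the theory is now well developed. In 2013, Parsell, Prendiville and Wooley \cite{PPW} obtained the expected bound for all translation-dilation invariant systems when $s$ is large. They also gave lower bounds coming from coordinate slices. Bourgain and Demeter \cite{BD2} introduced decoupling into this problem. Guo and Zhang \cite{GZ} then found the sharp exponent, for every $s$, for the Parsell--Vinogradov systems $\D=\{a:1\le|a|\le k\}$. Guo and Zorin-Kranich \cite{GZK} added the constraints $a_i\le k_i$. Recently, Wooley \cite{W3} gave another proof for one of their two-dimensional families, and extended it to related systems.

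Much less is known for unequal sides, which arise for instance in multi-parameter ergodic theory \cite{BMSW}. Arkhipov, Karatsuba and Chubarikov studied mean values over such boxes in \cite{AKC1,AKC2}; see \cite[Chapter 4]{ACK}. Their exponents carry an excess which tends to zero only as $s\to\infty$. The shape of the box matters. If $(1,1)\in\D\subset\Z^2$, then \eqref{HL} is false for every fixed $s$ once $N_1$ is a large enough power of $N_2$, since the solutions on a single row are too numerous. To our knowledge, neither the order of $M_{2s}(N)$ nor the range of shapes in which \eqref{HL} holds has been determined.

\subsection{Main Results}
Write $X=\max(2,N_1,\dots,N_d)$ and $[d]=\{1,\dots,d\}$. For $J\subset[d]$, let $\D_J$ be the set of $a\in\D$ supported in $J$. We begin with rectangles.

\begin{main}\label{m1}
Let $d=2$ and $(1,1)\in\D$, and put $\lambda_0=\sum_{(j,0)\in\D}j$. Suppose that $p>2\max(\kappa_1,\kappa_2)$. Then there is $\delta>0$ such that, for all $N_1\ge N_2\ge1$,
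\begin{equation}\label{two}
M_p(N)=\bigl(1+O(X^{-\delta})\bigr)\Bigl(C_p(\D)N_1^{p-\kappa_1}N_2^{p-\kappa_2}+C_p(\D_{\{1\}})N_1^{p-\lambda_0}N_2\Bigr),
\end{equation}
and both constants are finite and positive. If $\kappa_1=\kappa_2$ and $(2,0)\in\D$, then this conclusion is false for every $2\le p\le2\kappa_1$.
\end{main}

\begin{remark}
For the Parsell--Vinogradov system of degree $k\ge2$ we have $\kappa_1=\kappa_2=\binom{k+2}3$. Thus, for $s>\binom{k+2}3$ and $N_1\ge N_2$ with $N_1\to\infty$, the formula \eqref{HL} holds if and only if
$$N_1^{\binom{k+1}3}=o\Bigl(N_2^{\,2s-1-\binom{k+2}3}\Bigr).$$
\end{remark}

In higher dimensions there are more competing terms.

\begin{definition}
For $I\subset J\subset[d]$, let $\D(I,J)$ be the set of $a\in\D_J$ whose support meets $I$. Set
$$T_{I,J}(N)=\prod_{i\in I}N_i^{p}\prod_{i\in J\setminus I}N_i^{p/2}\prod_{i\notin J}N_i\prod_{a\in\D(I,J)}N^{-a},$$
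and write $T_J=T_{J,J}$ and $T=\max_{I\subset J}T_{I,J}$.
\end{definition}

The term $T_{I,J}$ accounts for the solutions which are constant in the coordinates outside $J$, diagonal in those of $J\setminus I$, and generic in those of $I$.

\begin{main}\label{m2}
Let $d\ge1$, $2\le p<\infty$ and $\epsilon>0$. For all $N$ and all coefficients $|c(x)|\le1$,
\begin{equation}\label{upper}
\int_{\T^{\D}}\Bigl|\sum_{x\in B(N)}c(x)e(P(x))\Bigr|^pdP\lesssim X^{\epsilon}\,T(N).
\end{equation}
If $p$ is an even integer, then $M_p(N)\gtrsim T(N)$.
\end{main}

\begin{main}\label{m3}
Let $p\ge4$, $\gamma>0$ and $\emptyset\ne J\subset[d]$. There is $\delta>0$ with the following property. If $T_J(N)\ge X^{\gamma}T_{I',J'}(N)$ for every pair $(I',J')\ne(J,J)$, then $0<C_p(\D_J)<\infty$ and
\begin{equation}\label{chamber}
M_p(N)=\bigl(C_p(\D_J)+O(X^{-\delta})\bigr)T_J(N).
\end{equation}
\end{main}

\begin{remark}
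Take the Parsell--Vinogradov system, let $N_1\ge\dots\ge N_d$, and put $K_j=\binom{k+j}{j+1}$. Main Theorem \ref{m2} says that, up to a factor $X^\epsilon$, the order of $M_{2s}(N)$ is
$$(N_1\cdots N_d)^s+\sum_{j=1}^d(N_1\cdots N_j)^{2s-K_j}N_{j+1}\cdots N_d .$$
Indeed, $T_{I,J}/T_{\emptyset,J}=\prod_{i\in J}N_i^{s-K_{|J|}}\prod_{i\in J\setminus I}N_i^{K_{|J\setminus I|}-s}$, so that $T_{I,J}\le\max(T_J,T_{\emptyset,J})$. For cubes this is the theorem of \cite{GZ}. For $d=k=2$ and $s=4$, on the rectangle with sides $L^3$ and $L$, the bound is $L^{16+\epsilon}$. Decoupling modulo $(L,L)$ with the sharp exponent for squares, and then using \cite{BDG} on each row, would give only $L^{18+\epsilon}$.
\end{remark}

\begin{remark}
We do not obtain an asymptotic formula when a term with $I\neq J$ dominates. For $d\ge3$ we also exclude ties between the largest terms.
\end{remark}

{\bf Organization}. In Section \ref{s2} we state a decoupling inequality which implies \eqref{upper}. In Section \ref{s3} we reduce it to a broad estimate and outline the remaining arguments. Section \ref{s4} proves the broad estimate. Section \ref{s5} treats the major arcs. In Section \ref{s6} we estimate a Weyl sum from which the largest rows have been deleted, and we prove Main Theorem \ref{m3}. Section \ref{s7} proves \eqref{two}. Section \ref{s8} contains the lower bounds.

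{\bf Notation}. We write $e(t)=e^{2\pi it}$, and $|a|$ is the sum of the coordinates of $a$. Constants in $\lesssim$, $\approx$ and $O(\cdot)$ may depend on $\D$, $p$ and fixed parameters such as $\epsilon,\gamma$, but not on the box or on the functions. The small constants $\epsilon,\delta>0$ may change from line to line, except in Section \ref{s4}.

\section{Residue Classes and Decoupling}\label{s2}
\subsection{Adapted Functions}
For $P\in\T^{\D}$ and $t\in\Z^d$, define the Taylor coefficients by $P(t+x)=P(t)+\sum_{a\in\D}P_a(t)x^a$. The map $P\mapsto(P_a(t))_a$ is an automorphism of $\T^\D$, and
\begin{equation}\label{taylor}
P_a(t')=\sum_{b\ge a}\binom ba(t'-t)^{b-a}P_b(t).
\end{equation}

\begin{definition}
For $\beta\in\Z_{\ge0}^d$, a \emph{$\beta$-class} is a set $\tau=\prod_i(t_i+2^{\beta_i}\Z)$. Put
$$\Lambda_\tau=\{Q\in\T^\D:\ 2^{a\cdot\beta}Q_a(t)=0\text{ for all }a\in\D\}.$$
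By \eqref{taylor}, this finite group does not depend on $t\in\tau$. Each $Q\in\Lambda_\tau$ takes a constant value $Q(\tau)$ on $\tau$. A bounded measurable function $f$ on $\T^\D$ is \emph{adapted} to $\tau$ if
$$f(P+Q)=e(Q(\tau))f(P)\quad\text{for all }P\in\T^\D\text{ and }Q\in\Lambda_\tau .$$
Let $A(\beta)$ be the best constant in $\|\sum_\tau f_\tau\|_p^p\le A(\beta)\sum_\tau\|f_\tau\|_p^p$, where $\tau$ runs over the $\beta$-classes and $f_\tau$ is adapted to $\tau$.
\end{definition}

The function $e(P(x))$ is adapted to every class containing $x$. A function adapted to $\tau'\subset\tau$ is adapted to $\tau$. If $f$ is adapted to $\tau$, then $|f|$ is $\Lambda_\tau$-invariant, and $f$ stays adapted after multiplication by a bounded $\Lambda_\tau$-invariant function.

Define linear forms and their maximum by
$$\Gamma_{I,J}(\beta)=\Bigl(\frac p2-1\Bigr)\sum_{i\in J}\beta_i+\frac p2\sum_{i\in I}\beta_i-\sum_{a\in\D(I,J)}a\cdot\beta,\qquad\Gamma=\max_{I\subset J}\Gamma_{I,J}\ge0,$$
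and put $\Gamma_J=\Gamma_{J,J}$. Thus $T_{I,J}(N)=|B(N)|\,2^{\Gamma_{I,J}(\log_2N)}$.

\begin{theorem}\label{dec}
For $2\le p<\infty$ and $\epsilon>0$ we have $A(\beta)\lesssim2^{\Gamma(\beta)+\epsilon|\beta|}$ for all $\beta$.
\end{theorem}

\begin{proof}[Proof of \eqref{upper}]
Choose $N_i\le2^{\beta_i}<2N_i$. Each $\beta$-class contains at most one point of $B(N)$. Apply Theorem \ref{dec} to the functions $c(x)e(P(x))$.
\end{proof}

\subsection{Reduction}\label{red}
We prove Theorem \ref{dec} by induction on $d$, the case $d=0$ being trivial.
\begin{enumerate}
\item \emph{Rescaling.} Let $\tau\ni t$ be a $\beta$-class and put $(\phi P)(x)=P(t+2^\beta x)-P(t)$, where $2^\beta x=(2^{\beta_i}x_i)_i$. Then $\phi$ is a surjective endomorphism of $\T^\D$ with kernel $\Lambda_\tau$. If $\sigma$ is a $\beta'$-class, a function adapted to $t+2^\beta\sigma$ has the form $e(P(t))\tilde f(\phi P)$ with $\tilde f$ adapted to $\sigma$. So decoupling $\tau$ into $(\beta+\beta')$-classes costs at most $A(\beta')$. Together with H\"older's inequality, this gives
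$$A(\beta+\beta')\le A(\beta)A(\beta'),\qquad1\le A(\beta)\le2^{p|\beta|}.$$
\item \emph{Slabs.} An \emph{$i$-slab} is a family of $\beta$-classes with the same $i$-th factor. Let $J=[d]\setminus\{i\}$. If $f$ is adapted to $\tau$, then every translate of $f$, restricted to $\T^{\D_J}$, is adapted to the projection of $\tau$. By Fubini's theorem and the induction hypothesis, decoupling within a slab costs $O(2^{\Gamma(\beta)+\epsilon|\beta|})$. If some $\beta_i\le\epsilon|\beta|$, the theorem follows by H\"older's inequality over the $i$-slabs.
\item \emph{Generic directions.} Call $w\in\Z_{>0}^d$ generic if the numbers $a\cdot w$, $a\in\D$, are distinct. Generic directions are dense. Hence, given $\epsilon$, there is a finite set of generic $w$ such that each $\beta$ with $\min\beta_i>\epsilon|\beta|$ satisfies $jw\le\beta$ and $|\beta-jw|\le C\epsilon|\beta|+C_\epsilon$ for one of them and some integer $j\ge0$.
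\end{enumerate}
By (1) and (3), it remains to prove for each generic $w$ that
\begin{equation}\label{goal}
\eta:=\lim_{j\to\infty}j^{-1}\log_2A(jw)\le\Gamma(w).
\end{equation}
The limit exists by submultiplicativity. We fix $w$, and put $\omega_a=a\cdot w$ and $W=|w|$.

\section{Broad--Narrow Method}\label{s3}
\subsection{Basic Decomposition}
Let $K=2^j$ with $j\ge1$. A class of \emph{level} $m$ is an $mjw$-class. It has $K^W$ children of level $m+1$. Let $f_\theta$ be adapted to the classes $\theta$ of level $n$. We define $g_\tau$ by descending induction on the level, starting with $g_\theta=f_\theta$.

Suppose that $g_{\tau'}$ is defined for the children $\tau'$ of $\tau$. A child is \emph{significant} at $P$ if
$$|g_{\tau'}(P)|\ge K^{-W}\max_{\tau''}|g_{\tau''}(P)|>0 .$$
Call $P$ \emph{broad} for $\tau$ if, for each $i$, there are two significant children with different $i$-th factors. Put
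$$g_\tau=1_{\{\text{broad for }\tau\}}\sum_{\tau'}g_{\tau'},\qquad b_\tau=\sum_{\tau'}g_{\tau'}-g_\tau .$$
Both functions are adapted to $\tau$. With $g=g_{\Z^d}$ we have
\begin{equation}\label{tel}
\sum_\theta f_\theta=g+\sum_{m=0}^{n-1}\ \sum_{\tau\text{ of level }m}b_\tau .
\end{equation}

\begin{proposition}[Broad Estimate]\label{broad}
For each $\epsilon\in(0,1)$ there is $n\ge1$ such that, for every $K$ and all $f_\theta$,
\begin{equation}\label{br}
\|g\|_p^p\le K^{n(\Gamma(w)+2pW\epsilon)}\sum_\theta\|f_\theta\|_p^p .
\end{equation}
\end{proposition}

\begin{proof}[Proof of \eqref{goal}, assuming Proposition \ref{broad}]
If $P$ is not broad for $\tau$, then all significant children lie in one slab. The children outside that slab contribute at most $\max|g_{\tau'}(P)|$. Each child lies in $d$ maximal slabs. So (1) and (2) of Section \ref{red} give
$$\|b_\tau\|_p^p\lesssim K^{\Gamma(w)+\epsilon}\sum_{\tau'}\|g_{\tau'}\|_p^p .$$
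At each of the other $n-1$ levels we use the constant $A(jw)$, together with $|g_\tau|\le|\sum g_{\tau'}|$. Then \eqref{tel} yields
$$A(njw)\lesssim_n K^{n(\Gamma(w)+2pW\epsilon)}+K^{\Gamma(w)+\epsilon}A(jw)^{n-1}.$$
Let $j\to\infty$. We find that $\eta\le\Gamma(w)+2pW\epsilon$ or $n\eta\le\Gamma(w)+\epsilon+(n-1)\eta$. As $\epsilon$ is arbitrary, \eqref{goal} follows.
\end{proof}

\subsection{Sketch of the Broad Estimate}
We choose a random $P$ and a random descending chain of classes, and record the entropy of $P$ modulo many subgroups. After averaging over levels and over dilations, this entropy becomes a piecewise linear function. Its slope in the direction of the monomial $x^a$ is $\omega_ac_a$, with $0\le c_a\le1$. Orthogonality bounds the growth of $\|g\|_p$ in terms of the $c_a$. Broadness gives $c_a\le c_{a+e_i}$. Maximizing under these constraints gives at most $\Gamma(w)$.

The broad--narrow dichotomy is due to Bourgain and Guth \cite{BG}. Its combination with orthogonality and a Kakeya-type inequality comes from \cite{BD1,BDG}. Exact local constancy is a known advantage of working with congruences; see \cite{GLY}. Averaging entropy over scales goes back to Furstenberg; see Hochman and Shmerkin \cite{HS}. The resulting linearity is analogous to the formula of Ledrappier and Young \cite{LY}. A different use of entropy in decoupling appears in \cite{OR}.

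\subsection{Sketch of the Asymptotic Formulas}
For each $P$ we delete from $F_N(P)$ a bounded number of rows. Kim and Song \cite[Section 6]{KS} use this device for phases which are linear in the long variable, and they locate the exceptional rows by Dirichlet approximation. We select the rows by their size instead, separately in every residue class. The selections made at consecutive levels differ only by terms controlled by several distinct rows at once. Theorem \ref{dec} then sums these differences.

\section{Entropy and Broad Estimate}\label{s4}
Fix $\epsilon$, and suppose that for every $n$ the inequality \eqref{br} fails for some $K$ and $f_\theta$. Then it also fails with sums in place of integrals, over some coset $V$ of the finite group of $K^{n\max\omega_a}$-torsion points. This group contains all the $\Lambda_\tau$.

In this section, logarithms and Shannon entropies $H$ are taken to base $K$. All constants are independent of $n$ and $K$. We shall use the Gibbs inequality: if $Y$ takes values in a finite set and $\psi\ge0$, then
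\begin{equation}\label{gibbs}
\mathbb E\log\psi(Y)+H(Y)\le\log\sum_y\psi(y),
\end{equation}
with equality when the law of $Y$ is proportional to $\psi$.

\subsection{A Random Chain of Classes}
Choose $P\in V$ with probability proportional to $|g(P)|^p$, and put $\tau_0=\Z^d$. Suppose that $\tau_m=\tau$ has been chosen, with $m<n$ and $g_\tau(P)\ne0$. Then $P$ is broad for $\tau$. Put
$$\Sigma=\sum_{\tau'}|g_{\tau'}(P)|^2,\qquad\pi_0(\tau')=|g_{\tau'}(P)|^2/\Sigma .$$
For each $i$ select two significant children with different $i$-th factors, by a rule depending only on $\tau$ and the numbers $|g_{\tau'}(P)|$. Let $\pi_1$ be the average of these $2d$ point masses. Choose $\tau_{m+1}$ with the law $\pi=(1-\epsilon)\pi_0+\epsilon\pi_1$. Then $g_{\tau_{m+1}}(P)\ne0$, and
\begin{equation}\label{spread}
\text{every slab of children has $\pi$-measure at most }1-\epsilon/(2d).
\end{equation}
A significant child has $\pi_0(\tau')\ge K^{-3W}$. By the concavity of entropy,
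\begin{equation}\label{cross}
\sum_{\tau'}\pi(\tau')\log\frac1{\pi_0(\tau')}\le(1-\epsilon)H(\pi_0)+3W\epsilon\le H(\pi)+3W\epsilon .
\end{equation}

\begin{definition}
Let $\mathcal C$ be the convex cone of points $z=(u,v)\in\mathbb R\times\mathbb R^\D$ such that
\begin{equation}\label{cone}
\omega_{a+e_i}v_{a+e_i}\le\omega_av_a+w_iu\quad\text{whenever }a,\,a+e_i\in\D .
\end{equation}
For a lattice point $z\in\mathcal C$ with coordinates in $[0,n]$, and a class $\tau\ni t$ of level $u$, put
$$\Lambda(\tau,v)=\{Q:\ K^{\omega_av_a}Q_a(t)=0\text{ for all }a\in\D\}.$$
By \eqref{taylor} and \eqref{cone}, this group does not depend on $t\in\tau$. Its order is $K^{\omega\cdot v}$. Define
$$Y(z)=\bigl(\tau_u,\ P+\Lambda(\tau_u,v)\bigr),\qquad h(z)=H(Y(z))+\omega\cdot v .$$
\end{definition}

We write $\ee_0$ and $\ee_a$ for the basis vectors of $\mathbb R\times\mathbb R^\D$, and $\one$ for their sum. The cone $\mathcal C$ is invariant under translation by $\mathbb R\one$ and under increasing $u$. For fixed $u$, it is closed under the coordinatewise minimum $v\wedge v'$ and maximum $v\vee v'$. Let $[u,l,l']$ denote the point with $v_a=l$ for $|a|=1$ and $v_a=l'$ for $|a|\ge2$. It lies in $\mathcal C$ if $u,l\ge l'$.

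\begin{lemma}\label{basic}
Whenever all the terms are defined, we have
\begin{equation}\label{sub}
h(u,v)+h(u,v')\ge h(u,v\wedge v')+h(u,v\vee v').
\end{equation}
If $v\le v'$, we also have
\begin{gather}
0\le h(u,v')-h(u,v)\le\omega\cdot(v'-v),\label{lip}\\
0\le h(u+1,v)-h(u,v)\le h(u+1,v')-h(u,v')\le W.\label{super}
\end{gather}
In particular $h$ is Lipschitz, uniformly in $n$ and $K$.
\end{lemma}

\begin{proof}
The variables $Y(u,v)$ and $Y(u,v')$ together determine $Y(u,v\wedge v')$, and each determines $Y(u,v\vee v')$. So \eqref{sub} is the submodularity of entropy. If $v\le v'$, then $Y(u,v)$ determines $Y(u,v')$, and given the latter it takes at most $K^{\omega\cdot(v'-v)}$ values. This is \eqref{lip}. Next, $h(u+1,v)-h(u,v)=H(\tau_{u+1}\mid Y(u,v))$, which gives \eqref{super}. For the last assertion, compare both $(u,v)$ and $(u',v')$ with $(\max(u,u'),v\wedge v')$.
\end{proof}

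\begin{lemma}[Orthogonality]\label{orth}
Put $G_m=\mathbb E\log|g_{\tau_m}(P)|$. For $0\le m<n$,
$$2(G_m-G_{m+1})\le h[m+1,m+1,m]-h(m\one)+3W\epsilon .$$
\end{lemma}

\begin{proof}
Let $Y=Y(m\one)$, $Y'=Y[m,m+1,m]$ and $Y''=Y[m+1,m+1,m]$. Fix $\tau_m=\tau$. The group $\Lambda'$ occurring in $Y'$ and $Y''$ is generated by $\Lambda_\tau$ and the linear polynomials $K^{-(m+1)w_i}x_i$. It contains $\Lambda_\tau$ with index $K^W$. It is contained in $\Lambda_{\tau'}$ for each child $\tau'$. Hence $\Sigma$ and $\pi$ are functions of $Y'$.

The characters $Q\mapsto e(Q(\tau'))$ of $\Lambda'$ are distinct. So the mean of $|\sum g_{\tau'}|^2$ over $P+\Lambda'$ equals $\Sigma$. Applying \eqref{gibbs} conditionally on $Y'$, we obtain
$$2G_m+H(Y\mid Y')\le W+\mathbb E\log\Sigma .$$
By \eqref{cross}, we have $\mathbb E\log\Sigma-2G_{m+1}\le H(Y''\mid Y')+3W\epsilon$. Add these two inequalities, and note that each of $Y$ and $Y''$ determines $Y'$.
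\end{proof}

At the two ends of the chain, \eqref{gibbs} gives
\begin{equation}\label{ends}
pG_0+h(0)=\log\sum_V|g|^p,\qquad pG_n+h(n\one)\le\log\sum_\theta\sum_V|f_\theta|^p .
\end{equation}
For the second inequality we used that $|f_\theta|$ is constant on the cosets of $\Lambda_\theta$, which have $K^{n\sum\omega_a}$ elements.

\subsection{Two Averaged Entropy Functions}
For lattice points $z\in\mathcal C$, define
$$\bar h(z)=\lim_{n\to\infty}\frac1n\sum_m\bigl(h(m\one+z)-h(m\one)\bigr).$$
The sum runs over the $n-O_z(1)$ values of $m$ for which the terms are defined. The limit is taken along a subsequence on which it exists for all $z$. The function $\bar h$ satisfies Lemma \ref{basic}, vanishes at $0$, and obeys
\begin{equation}\label{stat}
\bar h(z+\one)=\bar h(z)+\bar h(\one).
\end{equation}
The failure of \eqref{br}, together with Lemma \ref{orth} and \eqref{ends}, shows that
$$\Gamma(w)+2pW\epsilon\le\tfrac p2\bar h[1,1,0]-\bar h(\one)+\tfrac32pW\epsilon .$$
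We shall reach a contradiction by proving that
\begin{equation}\label{want}
\tfrac p2\,\bar h[1,1,0]-\bar h(\one)\le\Gamma(w).
\end{equation}

Extend $\bar h$ to a Lipschitz function on $\mathcal C$. By the Arzel\`a--Ascoli theorem, the limit
$$\hh(z)=\lim_{R\to\infty}\frac1{\ln R}\int_1^R\frac{\bar h(Lz)}{L}\,\frac{dL}{L}$$
exists on $\mathcal C$ along some sequence of $R$. The function $\hh$ is Lipschitz and positively homogeneous of degree one. Every point of $\mathcal C$ is within bounded distance of a lattice point of $\mathcal C$. So \eqref{stat} gives $\hh(z+l\one)=\hh(z)+l\bar h(\one)$ for real $l$.

Suppose that a linear inequality among finitely many values $\bar h(Lz_j)$ holds up to $O(1)$ for all large multiples $L$ of a fixed integer. Then it holds exactly for the values $\hh(z_j)$. In particular, in the interior of $\mathcal C$ and in the sense of distributions,
\begin{equation}\label{signs}
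0\le\partial_0\hh\le W,\quad0\le\partial_a\hh\le\omega_a,\quad\partial_0\partial_a\hh\ge0,\quad\partial_a\partial_b\hh\le0\ \ (a\ne b).
\end{equation}

Order $\D$ by declaring $a\prec b$ if $|a|<|b|$, or if $|a|=|b|$ and $\omega_a<\omega_b$. Define the open convex cones
\begin{gather*}
\mathcal U=\{z\in\operatorname{int}\mathcal C:\ u<v_b\text{ for all }b\},\\
\Omega_a=\{z\in\mathcal U:\ v_b>v_a\text{ for }b\prec a,\ v_b<v_a\text{ for }b\succ a\},\qquad\Omega=\bigcap_a\Omega_a .
\end{gather*}
The cone $\Omega$ is not empty: take $u=0$, and let $v_a>0$ decrease rapidly along $\prec$.

\begin{lemma}[Linearity]\label{linear}
There are $\nu\in[0,W]$ and $c_a\in[0,1]$ such that $\partial_0\hh=\nu$ on $\mathcal U$ and $\partial_a\hh=\omega_ac_a$ on $\Omega_a$. Moreover,
\begin{equation}\label{values}
\bar h(\one)=\nu+\sum_{a\in\D}\omega_ac_a,\qquad\bar h[1,1,0]\le\nu+\sum_{i=1}^dw_ic_{e_i}.
\end{equation}
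\end{lemma}

\begin{proof}
Each first derivative of $\hh$ is homogeneous of degree zero and invariant under translation by $\mathbb R\one$. So the distributional Hessian annihilates both $z$ and $\one$. Its first row gives
$$\sum_b(v_b-u)\,\partial_0\partial_b\hh=0 .$$
By \eqref{signs}, the terms are nonnegative measures on $\mathcal U$. Hence $\partial_0\partial_b\hh=0$ on $\mathcal U$ for every $b$, and then $\partial_0^2\hh=0$ there as well. So $\partial_0\hh$ is constant on $\mathcal U$.

On $\mathcal U$ we now have $\sum_b\partial_a\partial_b\hh=\sum_bv_b\,\partial_a\partial_b\hh=0$ for every $a$. It follows that
$$\sum_{a\ne b}(v_a-v_b)^2\,\partial_a\partial_b\hh=0 .$$
The terms are nonpositive measures. Hence $\partial_a\partial_b\hh=0$ on $\Omega_a$ for all $b\neq a$, and then $\partial_a^2\hh=0$ there too. So $\partial_a\hh$ is constant on $\Omega_a$.

By homogeneity, $\hh(u,v)=\nu u+\sum\omega_ac_av_a$ on the closure of $\Omega$. This closure contains $\one$ and $[0,1,0]$, since adding a point of $\Omega$ to either of them gives a point of $\Omega$. We obtain the first part of \eqref{values}, and also $\hh[0,1,0]=\sum w_ic_{e_i}$.

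For an integer $L\ge1$, apply \eqref{sub} to $[1,1,1]$ and $[1,L,0]$, and apply \eqref{stat} to $[1,L,1]$. This gives
\begin{equation}\label{split}
\bar h[1,1,0]\le\bigl(\bar h[1,L,0]-\bar h[0,L,0]\bigr)+\bigl(\bar h[0,L,0]-\bar h[0,L-1,0]\bigr).
\end{equation}
By \eqref{super} and \eqref{stat}, the first bracket is at most $\bar h(z+\ee_0)-\bar h(z)$ for every lattice point $z\in\mathcal C$ with $\min v_a\ge u+L$. Sum this along large dilates of a segment in $\mathcal U$ parallel to $\ee_0$. We see that the first bracket is at most $\nu$. Summing \eqref{split} over $L\le L'$ now gives
$$L'(\bar h[1,1,0]-\nu)\le\bar h[0,L',0].$$
Therefore $\bar h[1,1,0]-\nu\le\hh[0,1,0]$.
\end{proof}

\subsection{Monotonicity of the Slopes}
\begin{lemma}\label{mono}
If $a$ and $a'=a+e_i$ belong to $\D$, then $c_a\le c_{a'}$.
\end{lemma}

\begin{proof}
We first find a point at which only the constraint \eqref{cone} for the pair $a,a'$ is active. Let $\delta>0$ be small and rational. Put $v_a=1/\omega_a$ and $v_{a'}=1/\omega_{a'}$, and for the other $b\in\D$ put
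$$v_b=\begin{cases}
\delta^{-1-|a|+|b|}&\text{if }b\prec a,\\
v_a-\delta&\text{if }a\prec b\text{ and }|b|=|a|,\\
v_{a'}+\delta&\text{if }b\prec a'\text{ and }|b|=|a'|,\\
\delta^{1+|b|-|a'|}&\text{if }a'\prec b.
\end{cases}$$
The point $z_0=(0,v)$ satisfies the strict inequalities between coordinates that define $\Omega_a$ and $\Omega_{a'}$.

Consider a pair $b$, $b'=b+e_j$ in $\D$. If $b\prec a$ or $a'\prec b'$, then $v_{b'}/v_b\to0$ as $\delta\to0$. Otherwise $|b|=|a|$, $\omega_b\ge\omega_a$ and $\omega_{b'}\le\omega_{a'}$. Then $\omega_{b'}v_{b'}\le1\le\omega_bv_b$, with equality throughout only for the pair $a,a'$. Thus all the other constraints are strict at $z_0$.

For small rational $\rho>0$, put
$$z_1=z_0+\rho\Bigl(\frac{\ee_a}{\omega_a}+\frac{\ee_{a'}}{\omega_{a'}}\Bigr),\qquad z_2=z_0+\rho\ee_0,\qquad z_3=z_2+\rho\frac{\ee_{a'}}{\omega_{a'}} .$$
These points lie in $\mathcal C$, and hence in the closure of $\Omega_a\cap\Omega_{a'}$. By Lemma \ref{linear},
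$$\hh(z_1)-\hh(z_0)=\rho(c_a+c_{a'}),\qquad\hh(z_3)-\hh(z_2)=\rho c_{a'} .$$
Now multiply $v$ and $\rho$ by any positive integer which makes all four points integral. It suffices to show, with $C$ independent of that integer, that
\begin{equation}\label{kak}
\bar h(z_1)-\bar h(z_0)\le2\bigl(\bar h(z_3)-\bar h(z_2)\bigr)+C.\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of \eqref{kak}]
Fix $m$, and write $Y_j=Y(m\one+z_j)$ and $\sigma=\tau_{m+\rho}$. Then $Y_3$ is a function of $(Y_0,\sigma)$. Conditionally on $Y_0$, take a copy $\sigma'$ of $\sigma$ which is independent of $(P,\sigma)$. Form $Y_3'$ from $(Y_0,\sigma')$. The pair $(Y_0,Y_3)$ carries the same information as $Y_2$. Each of $Y_3$ and $Y_3'$ determines $Y_1$. Therefore
\begin{equation}\label{copy}
2H(Y_2)-H(Y_0)=H(Y_0,Y_3,Y_3')\le2H(Y_3)-H(Y_1)+H(Y_0\mid Y_3,Y_3').
\end{equation}

We bound the last term. Let $\Lambda_0$, $\Lambda$ and $\Lambda'$ be the groups occurring in $Y_0$, $Y_3$ and $Y_3'$. Given $Y_3$ and $Y_3'$, the variable $Y_0$ takes at most $[\Lambda\cap\Lambda':\Lambda_0]$ values. Choose $t\in\sigma$ and $t'\in\sigma'$, and write $t_i'-t_i=K^{mw_i}\Delta$. Put $r=\omega_a(m+v_a)$, so that $\omega_{a'}(m+v_{a'})=r+mw_i$. The quotient $\Lambda/\Lambda_0$ is cyclic of order $K^\rho$, generated by
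$$Q(x)=K^{-r-mw_i-\rho}\bigl((x-t)^{a'}-(-t)^{a'}\bigr).$$
We have $K^rQ_a(t')=(a_i+1)\Delta K^{-\rho}$. So $lQ\in\Lambda'$ forces $K^\rho\mid l(a_i+1)\Delta$. Hence
$$[\Lambda\cap\Lambda':\Lambda_0]\le(a_i+1)\gcd(\Delta,K^\rho).$$
Condition on $P$, $\tau_m$ and $\sigma'$. For $0\le l\le\rho$, the event $K^{lw_i}\mid\Delta$ requires $l$ consecutive steps of the chain to fall in prescribed slabs. By \eqref{spread}, its probability is at most $(1-\epsilon/(2d))^l$. As $K$ is a power of $2$, we conclude that
$$H(Y_0\mid Y_3,Y_3')\le\log_2(a_i+1)+2dw_i/\epsilon=:C .$$
Thus \eqref{copy} gives $H(Y_1)-H(Y_0)\le2(H(Y_3)-H(Y_2))+C$. Passing from $H$ to $h$ adds $2\rho$ to both sides. Finally, average over $m$.
\end{proof}

\begin{proof}[Proof of \eqref{want}]
For $0<y<1$, let $I_y=\{i:c_{e_i}>y\}$. By Lemma \ref{mono}, we have $c_a>y$ for all $a\in\D(I_y,[d])$. Hence \eqref{values} gives
\begin{align*}
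\tfrac p2\bar h[1,1,0]-\bar h(\one)&\le\Bigl(\frac p2-1\Bigr)W+\frac p2\sum_iw_ic_{e_i}-\sum_a\omega_ac_a\\
&\le\int_0^1\Gamma_{I_y,[d]}(w)\,dy\le\Gamma(w).\qedhere
\end{align*}
\end{proof}
This proves Proposition \ref{broad}, Theorem \ref{dec} and \eqref{upper}.

\section{Weyl Sums and Major Arc Estimate}\label{s5}
We use the following inverse theorem of Green and Tao. It is the case of the torus $\mathbb R/\Z$ in \cite[Theorem 8.6]{GT}, in the corrected form stated in \cite{GTe}. Passing from their binomial basis to monomials changes $q$ by a bounded factor.

\begin{lemma}\label{weyl}
There is $C=C(\D)$ with the following property. Suppose that $0<\eta<1/2$, $\min N_i>\eta^{-C}$ and $|F_N(P)|\ge\eta|B(N)|$. Then there is an integer $1\le q\le\eta^{-C}$ such that $\|q\alpha_a\|_{\mathbb R/\Z}\le\eta^{-C}N^{-a}$ for all $a\in\D$.
\end{lemma}

Let $\mathfrak M(Z)$ be the set of points $P=P_0+(\xi_aN^{-a})_a$, where $P_0$ is rational of order $q\le Z$ and $\max|\xi_a|\le Z$. Its measure is $O(Z^{2|\D|+1}\prod N_i^{-\kappa_i})$. The arcs are disjoint if $\min N_i>2Z^3$. Split $B(N)$ into classes modulo $q$ and compare the sums with integrals. This gives
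\begin{equation}\label{approx}
F_N(P)=|B(N)|\bigl(S(P_0)\mathcal I(\xi)+O(Z^2/\min N_i)\bigr).
\end{equation}
Let $C_p(\D;Z)$ be the constant in \eqref{HL}, truncated to $q\le Z$ and $\max|\xi_a|\le Z$. For $\min N_i>2Z^3$ we obtain
\begin{equation}\label{trunc}
\int_{\mathfrak M(Z)}|F_N|^p=T_{[d]}(N)\Bigl(C_p(\D;Z)+O\bigl(Z^{2|\D|+3}/\min N_i\bigr)\Bigr).
\end{equation}

\begin{proposition}\label{major}
Suppose that, for some exponent $2\le p'<p$, the form $\Gamma_{[d]}$ equals $\Gamma$ at some $\zeta\in(0,\infty)^d$. Then $0<C_p(\D)<\infty$. Let $\gamma>0$, let $\sigma>0$ be small in terms of $\gamma$, and put $\mathfrak M=\mathfrak M(X^\sigma)$. There is $\delta>0$ such that, whenever $\min N_i\ge X^\gamma$,
$$\int_{\mathfrak M}|F_N|^p=\bigl(C_p(\D)+O(X^{-\delta})\bigr)T_{[d]}(N),\qquad\sup_{P\notin\mathfrak M}|F_N(P)|\lesssim X^{-\delta}|B(N)| .$$
\end{proposition}

\begin{proof}
The second estimate follows from Lemma \ref{weyl}. Apply \eqref{trunc} and \eqref{upper}, at the exponent $p'$, to the auxiliary box with sides $\lceil Z^{C'\zeta_i}\rceil$, where $C'$ is a large constant. We get $C_{p'}(\D;Z)\lesssim Z^\epsilon$.

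Next fix $P_0$ and $\xi$, and apply Lemma \ref{weyl} and \eqref{approx} to cubes whose side tends to infinity. This gives $|S(P_0)\mathcal I(\xi)|\lesssim(q+\max|\xi_a|)^{-1/C}$. Consequently
$$C_p(\D;2Z)-C_p(\D;Z)\lesssim Z^{\epsilon-(p-p')/C}.$$
Summing dyadically, we obtain $C_p(\D;Z)=C_p(\D)+O(Z^{-\delta})$ with a finite limit. The limit is positive because $S(0)=\mathcal I(0)=1$. Now use \eqref{trunc}.
\end{proof}

\begin{proof}[Proof of \eqref{chamber} for {$J=[d]$}]
For any $J$ and any $i\in J$, we have $T_J\le N_i^{p}\,T_{J\setminus\{i\}}$. So the hypothesis of Main Theorem \ref{m3} implies that
\begin{equation}\label{long}
N_i\ge X^{\gamma/p}\quad\text{for all }i\in J.
\end{equation}
Let $J=[d]$ and $p'=p-\min(1,\gamma/d)$. At the exponent $p'$, the term $T_{[d]}(N)$ is still the largest. So Proposition \ref{major} applies. By \eqref{upper} at the exponent $p'$,
$$\int_{\T^\D\setminus\mathfrak M}|F_N|^p\lesssim\bigl(X^{-\delta}|B(N)|\bigr)^{p-p'}M_{p'}(N)\lesssim X^{\epsilon-\delta(p-p')}\,T_{[d]}(N).\qedhere$$
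\end{proof}

\section{Deletion of Rows and Slice Estimate}\label{s6}
Fix $\emptyset\ne J\subsetneq[d]$, and write points as $(x',y)\in\Z^J\times\Z^{[d]\setminus J}$. A \emph{row} is a slice of the box on which $y$ is fixed. Let $F_y$ be the part of $F_N$ coming from the row $y$. Let $F^{[r]}(P)$ be the sum of the $r$ numbers $F_y(P)$ of largest modulus, or of all of them if there are at most $r$ rows. Ties are broken by a fixed ordering of the rows.

\begin{definition}
For a box $B(L)$ and $r\ge1$, put
$$U_r(L)=\sup\sum_{y_0,\dots,y_r}\int\min_{0\le j\le r}|F^{(j)}_{y_j}|^p,\qquad F^{(j)}_y(P)=\sum_{x':(x',y)\in B(L)}c_j(x')e(P(x',y)).$$
The sum is over distinct rows $y_0,\dots,y_r$. The supremum is over all coefficients $|c_j(x')|\le1$.
\end{definition}

The sum of $|F_y|^p$ over all rows but the largest has integral at most $U_1(N)$. Also, $\|F_y\|_p^p$ does not depend on $y$. It equals the mean value $M_p^J$ of the system $\D_J$ on the box with sides $(N_i)_{i\in J}$. Hence
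\begin{equation}\label{top}
\|F^{[1]}\|_p^p=M_p^J\prod_{i\notin J}N_i+O(U_1(N)),\qquad\|F^{[r]}-F^{[1]}\|_p^p\lesssim_r U_1(N).
\end{equation}

\subsection{Deleting the Largest Rows}
\begin{proposition}\label{delete}
Let $J^*\subset[d]$ and $\zeta\in[0,\log_2X]^d$ satisfy $\Gamma(\zeta)=\Gamma_{J^*}(\zeta)$. Suppose that $2^{\zeta_i}\ge N_i$ for $i\notin J$, and that $2^{\zeta_i}\le N_i$ for $i\in J^*$. Put $N(\vartheta)=(\lceil2^{-\vartheta\zeta_i}N_i\rceil)_i$. Then, for every fixed $r\ge1$,
$$\frac{\|F_N-F^{[r]}\|_p^p}{T_{J^*}(N)}\lesssim X^\epsilon\sup_{0\le\vartheta\le1}\frac{U_r(N(\vartheta))}{T_{J^*}(N(\vartheta))}.$$
\end{proposition}

\begin{proof}
We may assume that there are more than $r$ rows. Fix a large $n$ and put $\beta_i=\lceil\zeta_i/n\rceil$. In this proof, a class of level $m$ is an $m\beta$-class. Each has $D=2^{|\beta|}\lesssim X^{d/n}$ children.

Let $F_{\tau,y}$ be the part of $F_y$ coming from the class $\tau$. Let $F_\tau^{[r]}$ be the sum of the $r$ largest of these, as $y$ varies. The selection depends only on the $\Lambda_\tau$-invariant functions $|F_{\tau,y}|$. So $F^{[r]}_\tau$ is adapted to $\tau$. A class of level $n$ meets at most one row. Therefore
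\begin{equation}\label{tel2}
F_N-F^{[r]}=\sum_{m=0}^{n-1}\ \sum_{\tau\text{ of level }m}E_\tau,\qquad E_\tau=\sum_{\tau'}F^{[r]}_{\tau'}-F^{[r]}_\tau,
\end{equation}
where $\tau'$ runs over the children of $\tau$. Each $E_\tau$ is adapted to $\tau$.

Fix $\tau$ and $P$. Let $\mathcal Y$ consist of $r$ rows with the largest values of $\sum_{\tau'}|F_{\tau',y}|$, and let $\mu$ be the next largest value. Let $\tau''$ be $\tau$ or one of its children. A row selected for $\tau''$ but not in $\mathcal Y$ satisfies $|F_{\tau'',y}|\le\mu$. A row of $\mathcal Y$ which is not selected for $\tau''$ is no larger than such a row. Hence
$$\Bigl|F^{[r]}_{\tau''}-\sum_{y\in\mathcal Y}F_{\tau'',y}\Bigr|\le2r\mu .$$
The sums over $\mathcal Y$ cancel in $E_\tau$. It follows that
$$|E_\tau|\le4rD\mu\le4rD^2\max_{\tau_0',\dots,\tau_r'}\ \max_{y_0,\dots,y_r\text{ distinct}}\ \min_j|F_{\tau_j',y_j}| .$$

Let $\tau$ have level $m$, and put $L=N(m/n)$. The rescaling of Section \ref{red}, with a suitable base point, carries $\tau\cap B(N)$ onto a box inside $B(L)$. It turns each $F_{\tau',y}$, up to a unimodular factor, into zero or into a row sum whose coefficients depend only on $\tau'$ and $x'$. Thus $\|E_\tau\|_p^p\lesssim D^{2p+r+1}U_r(L)$.

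There are $O_n(|B(N)|/|B(L)|)$ classes of level $m$ which meet $B(N)$. We have $m\beta=(m/n)\zeta+O(n)$, and $\Gamma_{J^*}$ involves only the coordinates in $J^*$. Hence
$$2^{\Gamma(m\beta)}|B(N)|/|B(L)|\approx_nT_{J^*}(N)/T_{J^*}(L).$$
By Theorem \ref{dec}, the inner sum in \eqref{tel2} satisfies
$$\Bigl\|\sum_\tau E_\tau\Bigr\|_p^p\lesssim_nX^{C/n}\,\frac{T_{J^*}(N)}{T_{J^*}(L)}\,U_r(L),$$
with $C$ independent of $n$. Take $n>C/\epsilon$.
\end{proof}

\subsection{Estimate for Two Rows}
\begin{lemma}\label{tworows}
Let $p\ge4$, and let $R\ge1$ be an integer. Let $\tilde L$ be obtained from $L$ by multiplying each side $L_i$, $i\notin J$, by $R$. If $T(\tilde L)\lesssim T_J(\tilde L)$ and $\max\tilde L_i\le X^2$, then
$$U_1(L)\lesssim X^\epsilon R^{-1}T_J(L).$$
\end{lemma}

\begin{proof}
We claim that $\int|F^{(0)}_yF^{(1)}_{y'}|^{p/2}$ depends on $y,y'$ only through the set $E=\{i:y_i\ne y_i'\}$. For $a\in\D_J$, the coefficient of $(x')^a$ in $P(x',y)$ is $\sum_{b:(a,b)\in\D}\alpha_{(a,b)}y^b$. Different $a$ involve disjoint sets of coefficients of $P$. The integer vectors $(y^b)_b$ and $((y')^b)_b$ both have the entry $1$ at $b=0$. They are equal if $(a,e_i)\notin\D$ for all $i\in E$, and otherwise they are linearly independent. So the coefficients of $(x')^a$ in the two rows are uniformly distributed, and $E$ determines whether they are equal or independent. This proves the claim.

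For each nonempty $E$, the box $B(\tilde L)$ has at least $R^{d-|J|+1}$ times as many pairs of rows of type $E$ as $B(L)$ has. Extend the sums to the rows of $B(\tilde L)$, and use the Cauchy--Schwarz inequality and $p\ge4$. We obtain
$$R^{d-|J|+1}U_1(L)\le\sup\int\Bigl(\sum_y|F_y^{(0)}|^{p/2}\Bigr)^2\le\sup\int\Bigl(\sum_y|F_y^{(0)}|^2\Bigr)^{p/2}.$$
The last integral is at most the mean of $\|\sum_y\pm F_y^{(0)}\|_p^p$ over random signs. By \eqref{upper}, it is $O(X^\epsilon T_J(\tilde L))$. Finally, $T_J(\tilde L)=R^{d-|J|}T_J(L)$.
\end{proof}

\begin{proof}[Proof of \eqref{chamber} for {$J\ne[d]$}]
Let $\mathcal O$ be the convex cone $\{\beta\ge0:\Gamma(\beta)=\Gamma_J(\beta)\}$. Suppose that $\beta'$ is obtained from $\beta\in\mathcal O$ by setting a coordinate $i\notin J$ to zero. Then
$$\Gamma_{I',J'}(\beta')\le\Gamma_{I'\setminus\{i\},J'\setminus\{i\}}(\beta)\le\Gamma_J(\beta)=\Gamma_J(\beta').$$
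By convexity, $\mathcal O$ is closed under decreasing the coordinates outside $J$.

By hypothesis there is $\sigma\in(0,1)$, depending only on $\gamma,p,\D$, such that $\mathcal O$ contains the vector $\ell$ given by
$$\ell_i=\log_2N_i\quad(i\in J),\qquad\ell_i=\log_2(X^\sigma N_i)\quad(i\notin J).$$
The vector $\zeta=\ell/(1+\sigma)$ satisfies the assumptions of Proposition \ref{delete} with $J^*=J$. Let $0\le\vartheta\le1$ and $L=N(\vartheta)$, and put $\vartheta'=1-\vartheta/(1+\sigma)\ge\sigma/2$. Then
$$L_i\approx2^{\vartheta'\ell_i}\quad(i\in J),\qquad L_i\lesssim N_i^{\vartheta'}\le X^{-\sigma^2/2}2^{\vartheta'\ell_i}\quad(i\notin J).$$
So Lemma \ref{tworows} applies to $L$ with $R=\lfloor X^{\sigma^2/2}\rfloor$. By Proposition \ref{delete} with $r=1$, and by the case $\vartheta=0$,
$$\|F_N-F^{[1]}\|_p^p+U_1(N)\lesssim X^{-\delta}T_J(N).$$
The terms $T_{I',J'}$ with $J'\subset J$ are those of the system $\D_J$, multiplied by $\prod_{i\notin J}N_i$. So the case of \eqref{chamber} proved in Section \ref{s5} applies to $M_p^J$. By \eqref{long}, it saves a power of $X$. Now \eqref{top} and Minkowski's inequality give \eqref{chamber}.
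\end{proof}

\section{Uniform Asymptotic Formula when $d=2$}\label{s7}
Assume the hypotheses of Main Theorem \ref{m1}, and take $J=\{1\}$. Let $r_0\ge1$ be the largest $b$ with $(1,b)\in\D$. For $0\le b\le r_0$, put
$$k_b=\max\{j:(j,b)\in\D\},\qquad\lambda_b=k_b(k_b+1)/2\ge1 .$$
Then $\kappa_1=\lambda_0+\dots+\lambda_{r_0}$ and $\kappa_2\ge r_0(r_0+1)$.

\subsection{Estimate for Several Rows}
\begin{lemma}\label{many}
If $1\le r\le r_0$ and $p\ge2(\lambda_0+\dots+\lambda_r)$, then
$$U_r(L)\lesssim L_2^{r+1}L_1^{p-\lambda_0-\dots-\lambda_r+\epsilon}.$$
\end{lemma}

\begin{proof}
Write $p=p_0+\dots+p_r$ with $p_b\ge2\lambda_b$. For distinct $y_0,\dots,y_r$ we have
$$\min_b|F^{(b)}_{y_b}|^p\le\prod_b|F^{(b)}_{y_b}|^{p_b}.$$
The terms of $P(x,y)$ which do not involve $x$ have no effect on these moduli. Expand the remaining terms in Newton's form
$$\sum_{b=0}^{r_0}P^{(b)}(x)\prod_{j<b}(y-y_j),$$
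where $y_j=0$ for $j>r$. This change of coefficients is unimodular. So the $P^{(b)}$ are independent and uniformly distributed among the polynomials of degree at most $k_b$ without constant term.

On the row $y_b$, the phase is a nonzero integer multiple of $P^{(b)}$ plus an integer combination of $P^{(0)},\dots,P^{(b-1)}$. Integrate successively in $P^{(r)},\dots,P^{(0)}$, absorbing the earlier polynomials into the coefficients. By \eqref{upper} with $d=1$, the integration in $P^{(b)}$ contributes $O(L_1^{p_b-\lambda_b+\epsilon})$. There are at most $L_2^{r+1}$ choices of rows.
\end{proof}

Put $p_*=2\max(\kappa_1,\kappa_2)\ge4$. On a square of side $L$, we have $T_{[2]}=L^{2p-\kappa_1-\kappa_2}$. The terms $T_{\emptyset,J'}$ and $T_{\{i\}}$ are at most $L^p$. Also $T_{\{1\},[2]}\le L^{\kappa_2-p/2}T_{[2]}$, and symmetrically for $T_{\{2\},[2]}$. Therefore
\begin{equation}\label{square}
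\Gamma_{[2]}\text{ is maximal at }(1,1)\text{ for }p\ge p_*,\text{ and strictly so for }p>p_*.
\end{equation}

\begin{proposition}\label{rest}
Let $G=F_N-F^{[r_0]}$. For all $N_1\ge N_2$,
$$\|G\|_{p_*}^{p_*}\lesssim X^\epsilon N_1^{p_*-\kappa_1}N_2^{p_*-\kappa_2}.$$
\end{proposition}

\begin{proof}
We work at the exponent $p_*$. Since $r_0+1\le\kappa_2\le p_*-\kappa_2$, Lemma \ref{many} gives $U_{r_0}(L)\lesssim L_1^\epsilon\,T_{[2]}(L)$ for every $L$. By \eqref{square}, we may apply Proposition \ref{delete} with $J^*=[2]$ and $\zeta=(\log_2N_2,\log_2N_2)$.
\end{proof}

\subsection{Proof of \eqref{two}}
Let $p>p_*$. Recall that
$$T_{[2]}=N_1^{p-\kappa_1}N_2^{p-\kappa_2},\qquad T_{\{1\}}=N_1^{p-\lambda_0}N_2 .$$
By \eqref{square} and $p>2\lambda_0$, Proposition \ref{major} applies to both $\D$ and $\D_{\{1\}}$. So both constants are finite and positive. We may assume that $X=N_1$ is large. Fix a small $\gamma>0$.

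{\bf Case 1}. Let $N_2\ge X^{1-\gamma}$. By \eqref{square}, if $\gamma$ is small then $T_{[2]}$ exceeds all the other terms by a fixed power of $X$. So \eqref{two} follows from Main Theorem \ref{m3}.

From now on let $N_2<X^{1-\gamma}$. Lemma \ref{many} with $r=1$ gives $U_1(N)\lesssim X^{\epsilon-\gamma}T_{\{1\}}$. By \eqref{top} and the one-dimensional case of Main Theorem \ref{m3},
\begin{equation}\label{rowterm}
\|F^{[r_0]}\|_p^p=\bigl(C_p(\D_{\{1\}})+O(X^{-\delta})\bigr)T_{\{1\}} .
\end{equation}

{\bf Case 2}. Let $N_2\le X^\gamma$. We have $|G|\le N_1N_2$ and $\kappa_1\ge\lambda_0+1$. So Proposition \ref{rest} gives
$$\|G\|_p^p\lesssim X^\epsilon T_{[2]}\le X^{\epsilon+p\gamma-1}T_{\{1\}}.$$
For $\gamma<1/(2p)$, this and \eqref{rowterm} imply \eqref{two}.

{\bf Case 3}. Let $X^\gamma<N_2<X^{1-\gamma}$. Take $\mathfrak M$ as in Proposition \ref{major}, and let $\mathfrak m$ be its complement. The integral of $|F_N|^p$ over $\mathfrak M$ is $(C_p(\D)+O(X^{-\delta}))T_{[2]}$. On $\mathfrak m$ we have
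$$|G|\le|F_N|+r_0N_1\lesssim X^{-\delta}N_1N_2 .$$
Since $p>p_*$, Proposition \ref{rest} gives $\int_{\mathfrak m}|G|^p\lesssim X^{-\delta}T_{[2]}$. Moreover, for small $\sigma$,
$$\int_{\mathfrak M}|F^{[r_0]}|^p\lesssim|\mathfrak M|N_1^p\lesssim X^{(2|\D|+1)\sigma}N_2^{-p}\,T_{[2]}\le X^{-\delta}T_{[2]} .$$
Hence $\|1_{\mathfrak m}F_N-F^{[r_0]}\|_p^p\lesssim X^{-\delta}T_{[2]}$. By \eqref{rowterm} and Minkowski's inequality,
$$\int_{\mathfrak m}|F_N|^p=C_p(\D_{\{1\}})T_{\{1\}}+O\bigl(X^{-\delta}(T_{\{1\}}+T_{[2]})\bigr).$$
Adding the two integrals proves \eqref{two}.\qed

\section{Necessity}\label{s8}
\begin{proof}[Proof of the lower bound in Main Theorem \ref{m2}]
We extend the construction of \cite[Section 3]{PPW}. Let $p=2s$ and $I\subset J$. Give all $2s$ points the same coordinates outside $J$. This can be done in $\prod_{i\notin J}N_i$ ways. Since $\D$ is a down-set, \eqref{system} then reduces to the equations with $a\in\D_J$.

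Next let $x_j$ and $y_j$ have the same coordinates in $J\setminus I$, for each $j$. This can be done in $\prod_{i\in J\setminus I}N_i^s$ ways. Only the equations with $a\in\D(I,J)$ remain. As the coordinates in $I$ vary, the vector $(\sum_jx_j^a)_{a\in\D(I,J)}$ takes at most $\prod_{a\in\D(I,J)}sN^a$ values. By the Cauchy--Schwarz inequality, the remaining equations have at least
$$\prod_{i\in I}N_i^{2s}\prod_{a\in\D(I,J)}(sN^a)^{-1}$$
solutions. Thus $M_{2s}(N)\gtrsim T_{I,J}(N)$.
\end{proof}

\begin{proof}[Proof of the last assertion of Main Theorem \ref{m1}]
Let $\kappa_1=\kappa_2=\kappa$ and $2\le p\le2\kappa$. Take $N_1=N_2=X\to\infty$. We may assume that both constants in \eqref{two} are finite. We have $T_{[2]}=X^{2p-2\kappa}\le X^p$. Since $\lambda_0\ge3$, we also have $T_{\{1\}}=o(X^p)$. So \eqref{two} would give
$$M_p(N)=C_p(\D)T_{[2]}+o(X^p).$$
Let $\mathfrak M=\mathfrak M(X^\sigma)$ with $\sigma$ small. By \eqref{trunc}, the integral over $\mathfrak M$ already equals $C_p(\D)T_{[2]}+o(X^p)$. On the other hand, $\int_{\mathfrak M}|F_N|^2\le|\mathfrak M|X^4=o(X^2)$, because $\kappa\ge2$. By Parseval's identity and H\"older's inequality,
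$$\int_{\T^\D\setminus\mathfrak M}|F_N|^p\ge\Bigl(\int_{\T^\D\setminus\mathfrak M}|F_N|^2\Bigr)^{p/2}=(1-o(1))X^p .$$
This is a contradiction.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AC} G. I. Arkhipov and V. N. Chubarikov, \emph{Multiple trigonometric sums}, Math. USSR-Izv. 10 (1976), 200--210.
\bibitem{ACK} G. I. Arkhipov, V. N. Chubarikov and A. A. Karatsuba, \emph{Trigonometric Sums in Number Theory and Analysis}, de Gruyter, 2004.
\bibitem{AKC1} G. I. Arkhipov, A. A. Karatsuba and V. N. Chubarikov, \emph{Multiple trigonometric sums and their applications}, Math. USSR-Izv. 17 (1981), 1--54.
\bibitem{AKC2} G. I. Arkhipov, A. A. Karatsuba and V. N. Chubarikov, \emph{Special cases of the theory of multiple trigonometric sums}, Math. USSR-Izv. 23 (1984), 17--82.
\bibitem{BD1} J. Bourgain and C. Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. 182 (2015), 351--389.
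\bibitem{BD2} J. Bourgain and C. Demeter, \emph{Mean value estimates for Weyl sums in two dimensions}, J. Lond. Math. Soc. 94 (2016), 814--838.
\bibitem{BDG} J. Bourgain, C. Demeter and L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. 184 (2016), 633--682.
\bibitem{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. 21 (2011), 1239--1295.
\bibitem{BMSW} J. Bourgain, M. Mirek, E. M. Stein and J. Wright, \emph{On a multi-parameter variant of the Bellow--Furstenberg problem}, Forum Math. Pi 11 (2023), e23.
\bibitem{GT} B. Green and T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. 175 (2012), 465--540.
\bibitem{GTe} B. Green and T. Tao, \emph{On the quantitative distribution of polynomial nilsequences -- erratum}, revised version, arXiv:1311.6170.
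\bibitem{GLY} S. Guo, Z. K. Li and P.-L. Yung, \emph{Improved discrete restriction for the parabola}, Math. Res. Lett. 30 (2023).
\bibitem{GZ} S. Guo and R. Zhang, \emph{On integer solutions of Parsell--Vinogradov systems}, Invent. Math. 218 (2019), 1--81.
\bibitem{GZK} S. Guo and P. Zorin-Kranich, \emph{Decoupling for moment manifolds associated to Arkhipov--Chubarikov--Karatsuba systems}, Adv. Math. 360 (2020), 106889.
\bibitem{HS} M. Hochman and P. Shmerkin, \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. 175 (2012), 1001--1059.
\bibitem{KS} J. Kim and H. Song, \emph{Discrete double Hilbert transforms along polynomial surfaces}, arXiv preprint, 2022.
\bibitem{LY} F. Ledrappier and L.-S. Young, \emph{The metric entropy of diffeomorphisms, II}, Ann. of Math. 122 (1985), 540--574.
\bibitem{OR} I. Oliveira and J. Ramos, \emph{An elementary proof of sharp $\ell^2$ decoupling for the paraboloid in $\mathbb R^3$}, arXiv:2612.38022.
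\bibitem{PPW} S. T. Parsell, S. M. Prendiville and T. D. Wooley, \emph{Near-optimal mean value estimates for multidimensional Weyl sums}, Geom. Funct. Anal. 23 (2013), 1962--2024.
\bibitem{W1} T. D. Wooley, \emph{The cubic case of the main conjecture in Vinogradov's mean value theorem}, Adv. Math. 294 (2016), 532--561.
\bibitem{W2} T. D. Wooley, \emph{Nested efficient congruencing and relatives of Vinogradov's mean value theorem}, Proc. Lond. Math. Soc. 118 (2019), 942--1016.
\bibitem{W3} T. D. Wooley, \emph{Efficient congruencing in $\mathbb Z[t]$ modulo $t^2$}, arXiv:2611.03487.
\end{thebibliography}

\end{document}
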